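\documentclass{amsart}
\usepackage{amssymb}
\usepackage{booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{{\rm SL}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Fake packings, pure gravity, and linear programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the modular bootstrap bound, the counterpart for three-dimensional gravity of the Cohn--Elkies bound, is asymptotic to $c/9.1266\ldots$ as the central charge $c$ grows. This value is attained by fake spectra that are discrete, have integer spins and multiplicities, and are invariant under the full modular group. Modular invariance therefore cannot reach the black hole threshold $c/12$. The construction also gives fake lattices with integer theta coefficients at the exponential rate of the Cohn--Elkies bound.
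\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

The linear programming bound of Cohn and Elkies \cite{CE} is sharp for sphere packing in dimensions 1, 2, 8, and 24 \cite{V,CKMRV,O2}. When it fails, the cause is a fake packing: a measure that passes the Fourier-analytic tests without coming from an arrangement of spheres. Cohn and Triantafillou \cite{CT} built such measures from modular forms, and de Courcy-Ireland, Dostert, and Viazovska \cite{dCDV} used one to rule out sharpness in dimension 6. As the dimension $d$ grows, the bound is $(e/2\pi)^{d/2+o(d)}$. This was conjectured in \cite{ACHLT} and proved by OpenAI \cite{O1}.

Hartman, Maz\'a\v{c}, and Rastelli \cite{HMR} showed that this linear program is one of a pair. If the characters of free bosons are replaced by Virasoro characters, it becomes the modular bootstrap, which bounds the lightest excitation in three-dimensional quantum gravity. Two questions about this second program have remained open, as far as we know. What is its asymptotic value? Do its fake solutions survive when one requires, as for a real spectrum, discreteness and integrality? We answer both, and then answer the second for packings as well.

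Let $c>1$, let $q=e^{2\pi i\tau}$, and let $\eta$ be Dedekind's function. The unitary Virasoro characters are
\[
\chi_0=(1-q)\frac{q^{-(c-1)/24}}{\eta(\tau)},\qquad \chi_h=\frac{q^{h-(c-1)/24}}{\eta(\tau)}\quad(h>0).
\]
A \emph{spectrum} is a positive measure $\mu$ on $[0,\infty)^2\setminus\{(0,0)\}$ whose partition function
\[
Z(\tau)=|\chi_0(\tau)|^2+\int\chi_h(\tau)\overline{\chi_{\bar h}(\tau)}\,d\mu(h,\bar h)
\]
converges absolutely for $\Im\tau>0$. The point $(h,\bar h)$ has \emph{energy} $h+\bar h$ and \emph{spin} $h-\bar h$. The \emph{gap} is the least energy in the support of $\mu$. For a compact unitary conformal field theory, $\mu$ counts the primary fields other than the vacuum, the spins are integers, and $Z$ is invariant under $\SL(2,\Z)$. Put
\begin{equation} \label{eqn:kappa}
\kappa=\frac2\pi\log(1+\sqrt2),\qquad \alpha=\frac{1+\kappa^2}{12}=\frac1{9.12663\ldots}
\end{equation}

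\begin{theorem} \label{thm:upper}
Let $\varepsilon>0$ and let $c$ be sufficiently large. Every spectrum satisfying $Z(iv)=Z(i/v)$ for $v>0$ has gap at most $(\alpha+\varepsilon)c$.
\end{theorem}

No stronger use of modular invariance can improve the constant.

\begin{theorem} \label{thm:main}
Let $\varepsilon>0$ and let $c$ be sufficiently large. There are pairs $h_i,\bar h_i>0$ with $h_i-\bar h_i\in\Z$, $h_i+\bar h_i\geq(\alpha-\varepsilon)c$, and $h_i+\bar h_i\to\infty$, such that
\[
|\chi_0|^2+\sum_{i=1}^\infty\chi_{h_i}\overline{\chi_{\bar h_i}}
\]
converges absolutely and is invariant under $\SL(2,\Z)$.
\end{theorem}

\begin{corollary} \label{cor:main}
For large $c$, every compact unitary conformal field theory has a non-vacuum primary of energy less than $c/9.126$. The bound $c/9.127$ does not follow from modular invariance of $Z$, even together with discreteness and integrality of the spins and multiplicities.
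\end{corollary}

For comparison, black holes appear at energy about $c/12$, and a long-standing aim of the modular bootstrap has been to bring the bound down to that threshold. Hellerman \cite{H} proved $c/6+O(1)$. The best asymptotic bound we know of is $c/8.503$ \cite{HMR}, and numerical extrapolation suggested $c/9.08$ \cite{AHT}. On the side of constructions, the Poincar\'e series of Maloney, Witten, and Keller \cite{MW,KM} has a continuous spectrum that is not positive \cite{BOSW}. Di Ubaldo and Perlmutter \cite{DP} restored positivity with gap $(c-1)/12$, still with a continuous spectrum. Table~\ref{table:bounds} summarizes these results.

\begin{table}[ht]
\begin{tabular}{lll}
\toprule
Source & Gap as $c\to\infty$ & Nature \\ \midrule
\cite{H} & $c/6$ & upper bound \\
\cite{HMR} & $c/8.503$ & upper bound \\
\cite{AHT} & $c/9.08$ & numerical estimate \\
Theorem~\ref{thm:upper} & $\mathbf{c/9.1266\ldots}$ & upper bound \\
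Theorem~\ref{thm:main} & $\mathbf{c/9.1266\ldots}$ & discrete, integral example \\
\cite{DP} & $c/12$ & continuous example \\ \bottomrule
\end{tabular}
\medskip
\caption{Bounds and constructions for the gap, to leading order.}
\label{table:bounds}
\end{table}

The fake packings of \cite{CT,dCDV} have non-integral coefficients, so one might hope to exclude them by integrality. The last step in the proof of Theorem~\ref{thm:main} shows that this cannot improve the exponent.

\begin{theorem} \label{thm:lattice}
Let $\lambda<1/\pi$ and let $d$ be sufficiently large. There are radii $r_i\geq\lambda\sqrt d$, tending to infinity, such that every radial Schwartz function on $\R^d$ satisfies
\[
f(0)+2\sum_{i=1}^\infty f(r_i)=\widehat f(0)+2\sum_{i=1}^\infty\widehat f(r_i).
\]
\end{theorem}

Here $\widehat f(p)=\int f(x)e^{-2\pi ip\cdot x}\,dx$. The formula imitates Poisson summation for an isodual lattice whose density, as $\lambda\to1/\pi$, reaches the rate $(e/2\pi)^{d/2}$. All these examples are fakes. We do not claim that they come from a field theory or a lattice, and we prove no new bound on packing densities.

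Theorems~\ref{thm:upper} and \ref{thm:main} match because both come from one subharmonic function on a strip. Its majorizing property shows that a function cannot concentrate inside the gap, and duality turns this into a fake spectrum. The idea of proving such a concentration inequality by harmonic measure is from \cite{O1}, and Salmon \cite{S} applied it to binary codes. Those arguments work with a Mellin transform and a generating polynomial, and our potential is different. To impose integer spin we use Poincar\'e series, as in \cite{MW,KM}, with two added spinning states in the spirit of \cite{DP}. The key observation is that the images of a seed solve a Klein--Gordon equation, so finite propagation speed preserves the gap exactly. Finally, we round the continuous spectrum to integers one energy shell at a time, without disturbing the earlier shells.

Section~\ref{sec:potential} constructs the potential, and Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}. Sections~\ref{sec:gap} to \ref{sec:seeds} produce a continuous fake spectrum. Section~\ref{sec:round} rounds it, proving Theorem~\ref{thm:main}, and Section~\ref{sec:lattice} proves Theorem~\ref{thm:lattice}. Throughout,
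\[
b^2=(c-1)/12 .
\]
Unless stated otherwise, constants $C$ depend only on parameters fixed before $b\to\infty$.

\section{The extremal potential} \label{sec:potential}

In this section, we construct the function responsible for the value of $\kappa$. Let $\Sigma=\{|\Im z|<1\}$, and let $\Omega$ be $\Sigma$ with the two real slits $|x|\geq\kappa$ removed.

\begin{proposition} \label{prop:U}
There is a continuous function $U$ on $\overline\Sigma$, invariant under $z\mapsto-z$ and $z\mapsto\bar z$, with the following properties.
\begin{enumerate}
\item $U$ is subharmonic on $\Sigma$, and $|\nabla U|\leq C(1+|z|)$. On $\Omega$ we have $U=\Re W$, where $W$ is holomorphic and continuous up to each side of the boundary.
\item $-|\Re z|-\kappa\leq U\leq0$, and $U=0$ when $\Im z=\pm1$. For real $x$ we have $U(x)\leq-|x|$, with equality on the slits.
\item For $0<y<1$, we have $U(x+iy)\leq U(iy)$, and $e^{U(x+iy)}$ is integrable in $x$.
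\item $-U(iy)/(1-y)$ increases to $\kappa$ as $y$ increases to $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\sinh(\pi\kappa/2)=1$, the principal branch of
\[
P(z)=\frac2\pi\arcsin\Big(\sinh\frac{\pi z}2\Big)
\]
is holomorphic on the simply connected domain $\Omega$. It is odd, and it preserves the signs of the real and imaginary parts. We have $|\Re P|\leq1$, with equality on the slits, and $\Re P=0$ when $\Im z=\pm1$. Also $P(z)=1+iz+o(1)$ as $\Re z\to+\infty$ in the upper half of the strip.

Let $W$ be the primitive of $-P$ with $W(i)=0$, and put $U=\Re W$. Then $U_x=-\Re P$ and $U_y=\Im P$. The function $U$ is even in $y$, and $U_y$ jumps upward across the slits, so $U$ is subharmonic. This gives (1) and (3), and shows that $U\leq0$ with equality on the two boundary lines.

On the imaginary axis,
\[
U(iy)=-\int_y^1p,\qquad p(y)=\frac2\pi\operatorname{arcsinh}\Big(\sin\frac{\pi y}2\Big).
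\]
The function $p$ increases from $0$ to $\kappa$ on $[0,1]$. This gives (4), and with $|U_x|\leq1$ it gives the lower bound in (2). On $[0,\kappa]$, $P$ is the inverse function of $p$. Therefore
\[
U(\kappa)=-\int_0^1p-\int_0^\kappa p^{-1}=-\kappa .
\]
The rest of (2) follows because $U_x=-1$ on $[\kappa,\infty)$ and $U_x\geq-1$ on $[0,\kappa]$.
\end{proof}

\section{The auxiliary function} \label{sec:upper}

In this section, we prove Theorem~\ref{thm:upper}. Put $a=\sqrt2\,b$, and give the energy $\Delta$ the radius $r$ defined by $r^2=2\Delta-a^2$. Consider a spectrum with gap greater than $b^2$ and $Z(iv)=Z(i/v)$. Then
\begin{equation} \label{eqn:theta}
\Theta(v):=\eta(iv)^2Z(iv)=\int e^{-\pi vr^2}\,d\sigma(r),\qquad\Theta(1/v)=v\,\Theta(v).
\end{equation}
The vacuum contributes to $\sigma$ the masses $1,-2,1$ at three imaginary radii, whose squares are the roots of
\[
Q(t)=(t+a^2)(t+a^2-2)(t+a^2-4).
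\]
Any other point contributes $\delta_r$ if $h\bar h>0$, and $\delta_r-\delta_{\sqrt{r^2+2}}$ if $h\bar h=0$, with $r$ real. Equation~\eqref{eqn:theta} is a summation formula for Gaussians on $\R^2$. We first extend it to other functions.

\begin{lemma} \label{lem:sum}
Let $f$ be a continuous radial function on $\R^2$ such that $f$ and $\widehat f$ are $O(e^{-2\pi a'|x|})$ for some $a'>a$. Then $\sigma(f)=\sigma(\widehat f\,)$, where values at imaginary radii are defined by analytic continuation.
\end{lemma}

\begin{proof}
Constants here may depend on $a$, $\sigma$, and $f$. For $v\leq1$, \eqref{eqn:theta} gives $\Theta(v)\leq Cv^{-1}e^{\pi a^2/v}$. Each non-vacuum point contributes at least $\frac v2e^{-\pi vr^2}$ to $\Theta(v)$. Taking $v=a/T$ shows that $|\sigma|([0,T])\leq CT^2e^{2\pi aT}$ for large $T$.

Extend $\sigma$ to non-radial functions by averaging over circles. Differentiating \eqref{eqn:theta} at $v=1$ shows that $\sigma(g)=\sigma(\widehat g)$ when $g$ is a polynomial times $e^{-\pi|x|^2}$. By Taylor expansion in $(w,p)$, the same holds for $g_{w,p}(x)=e^{2\pi ip\cdot x-\pi|x-w|^2}$. Now use the inversion formula
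\[
f=2\iint\langle f,g_{w,p}\rangle\,g_{w,p}\,dw\,dp .
\]
Put $M=\max(|w|,|p|)$. The decay of $f$ and $\widehat f$ gives $|\langle f,g_{w,p}\rangle|\leq Ce^{-2\pi a'M}$. The integrals of $|g_{w,p}|$ and $|\widehat g_{w,p}|$ against $|\sigma|$ are at most $C(1+M)^Ce^{2\pi aM}$. Fubini's theorem completes the proof.
\end{proof}

\begin{proposition} \label{prop:aux}
Let $\lambda>\kappa$ and let $a$ be large. There is a real function $f$ as in Lemma~\ref{lem:sum} such that $f$ and $\widehat f$ vanish at the three vacuum radii, and $F=\widehat f-f$ satisfies
\[
F(r)>F(\sqrt{r^2+2})>0\qquad\text{for }r\geq\lambda a .
\]
\end{proposition}

\begin{proof}
Choose $\delta>0$ with $(1+2\delta)\kappa<\lambda$. Put $a_1=(1+\delta)a$ and $a_2=(1+2\delta)a$. On the strip $|\Im z|<a_2$, let
\[
\varphi(z)=2\pi a_2^2\big(U(z/a_2)-U(ia_1/a_2)\big).
\]
By Proposition~\ref{prop:U}, $\varphi$ is subharmonic, $\varphi(ia_1)=0$, and $|\nabla\varphi|\leq C(a+|z|)$. With $L=2\pi\kappa\delta aa_2$, we have $\varphi\leq L$ everywhere and $\varphi(x)\leq L-2\pi a_2|x|$ for real $x$. By the choice of $\delta$, there is $\epsilon>0$ such that, for large $a$,
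\begin{equation} \label{eqn:margin}
L-2\pi(a_2-1)r\leq-2\pi a_1r-2\epsilon ar\qquad(r\geq\lambda a).
\end{equation}

We find a holomorphic function of size $e^\varphi$ by the standard $\bar\partial$ method. Let $\chi$ be a cutoff equal to $1$ near $ia_1$, supported within distance $1/a$ of it, with $|\nabla\chi|\leq Ca$. Put $g=\bar\partial\chi/(z-ia_1)$. H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} gives a solution of $\bar\partial u=g$ on the strip with
\[
\int|u|^2e^{-2\varphi}(1+|z|^2)^{-2}\leq\int|g|^2e^{-2\varphi}\leq Ca^2 .
\]
Then $G=\chi-(z-ia_1)u$ is holomorphic and $G(ia_1)=1$. The mean value inequality on discs of radius $1/(a+|z|)$ gives $|G|\leq(a+|z|)^Ce^\varphi$ for $|\Im z|\leq a_2-1$.

Multiply $G$ by $(z+ia_1)Q(z^2)^7e^{-z^2/a^2}$. Average over the symmetries $G(z)\mapsto G(-z)$ and $G(z)\mapsto\overline{G(\bar z)}$, having first normalized the value at $ia_1$ to be $2$. The result $H$ is even, is real on $\R$, vanishes to order at least $7$ at the vacuum radii, and satisfies
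\begin{equation} \label{eqn:H}
H(ia_1)=1,\qquad|H(z)|\leq a^Ce^{-(\Re z)^2/2a^2}e^{\varphi(z)}\quad(|\Im z|\leq a_2-1).
\end{equation}
View $H$ as a radial function on $\R^2$. If $\zeta^2=(x_1+iy)^2+x_2^2$, then $|\Im\zeta|\leq|y|$ and $(\Re\zeta)^2\geq|x|^2-y^2$. Shifting the contour in the direction of $p$ therefore gives
\begin{equation} \label{eqn:Hhat}
|\widehat H(p)|\leq a^Ce^{L-2\pi(a_2-1)|p|}.
\end{equation}

Define
\[
f_1=\frac{H}{r^2+a_1^2},\qquad f=Q\big(-\nabla^2/4\pi^2\big)f_1,\qquad\text{so that}\quad\widehat f=Q(r^2)\widehat f_1 .
\]
The differential operator has order $6$, so both $f$ and $\widehat f$ vanish at the vacuum radii. Cauchy's estimates, \eqref{eqn:margin}, and \eqref{eqn:H} give
\[
|f(r)|\leq(a+r)^Ce^{-2\pi a_1r-2\epsilon ar}\qquad(r\geq\lambda a).
\]

The transform $\widehat f_1$ is the convolution of $\widehat H$ with $2\pi K_0(k|\cdot|)$, where $k=2\pi a_1$. The addition formula for Bessel functions gives
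\[
\frac{\widehat f_1(r)}{2\pi}=K_0(kr)\int_{|p|<r}\widehat H(p)I_0(k|p|)\,dp+I_0(kr)\int_{|p|>r}\widehat H(p)K_0(k|p|)\,dp .
\]
The first integral, taken over all of $\R^2$, would equal $H(ia_1)=1$. The ratio $K_0/I_0$ is decreasing. Hence $\widehat f_1(r)/(2\pi K_0(kr))$ differs from $1$ by at most $2\int_{|p|>r}|\widehat H(p)|I_0(k|p|)\,dp$. By \eqref{eqn:margin} and \eqref{eqn:Hhat},
\[
F(r)=2\pi Q(r^2)K_0(kr)\big(1+O(e^{-\epsilon ar})\big)\qquad(r\geq\lambda a).
\]
The main term is positive, and its logarithmic derivative is at most $6/r-k\leq-a$. Between $r$ and $\sqrt{r^2+2}$, it therefore drops by a factor at least $e^{a/2r}$, which outweighs the error. The decay hypothesis holds for any $a'$ between $a$ and $a_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\lambda>\kappa$, and suppose the gap is at least $(1+\lambda^2)b^2$. Then all non-vacuum radii are at least $\lambda a$. The vacuum alone does not satisfy \eqref{eqn:theta}, so $\mu\neq0$. Proposition~\ref{prop:aux} now gives $\sigma(F)>0$, whereas Lemma~\ref{lem:sum} gives $\sigma(F)=0$.
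\end{proof}

\section{Opening a gap} \label{sec:gap}

In this section, we show that a Fourier transform can be prescribed on an interval at an exponentially small cost elsewhere.

A \emph{seed} is a real measure $\sigma$ consisting of finitely many atoms on $i(0,\infty)$ and a measure of at most exponential growth on $[0,\infty)$. We require that there be an even measurable function $D$, of at most exponential growth, such that
\begin{equation} \label{eqn:transform}
\int e^{-\pi wt^2}\,d\sigma(t)=w^{-1/2}\int_\R e^{-\pi p^2/w}D(p)\,dp\qquad(w>0).
\end{equation}
We call $D$ the \emph{transform} of $\sigma$. A finite measure has transform $\int\cos(2\pi pt)\,d\sigma(t)$.

\begin{proposition} \label{prop:extend}
For $0<\lambda<\kappa$, there is $\gamma>0$ such that the following holds for large $\beta$. Let $E_0$ be real, even, and measurable on $|p|\leq2\lambda\beta$, with $|E_0(p)|\leq e^{\gamma\beta^2+2\pi\beta|p|}$. Then there is a seed $\nu(t)\,dt$ on $[\kappa\beta,\infty)$, with $|\nu(t)|\leq e^{4\pi\beta t}$, whose transform $E$ satisfies
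\[
E=E_0\quad\text{for }|p|\leq2\lambda\beta,\qquad|E(p)|\leq e^{2\pi\beta|p|}\quad\text{for }|p|>2\lambda\beta .
\]
\end{proposition}

\begin{proof}
Let $f$ be a real linear combination of the Gaussians $e^{-\pi wt^2}$. Put
\begin{align*}
M_{\rm in}&=\int_{|p|\leq2\lambda\beta}|\widehat f\,|e^{2\pi\beta|p|}\,dp,\\
M_{\rm out}&=\int_{|p|>2\lambda\beta}|\widehat f\,|e^{2\pi\beta|p|}\,dp+\int_{|t|\geq\kappa\beta}|f|e^{4\pi\beta|t|}\,dt,
\end{align*}
and $M=M_{\rm in}+M_{\rm out}$. Fourier inversion gives $|f(t)|\leq M$ for $|\Im t|\leq\beta$.

The function $g(z)=f(\beta z)e^{-4\pi\beta^2W(z)}$ is holomorphic on $\Omega$ and grows at most exponentially. It is bounded by $M$ on the lines $\Im z=\pm1$. The integral of $|g|$ along each side of the slits is at most $M$. By Proposition~\ref{prop:U}(4), we can fix $0<y<1$ with $U(iy)+(1-y)\lambda<0$. Cauchy's formula
\[
g(z)=\frac1{2\pi i}\int_{\partial\Omega}g(\zeta)\frac{e^{-(\zeta-z)^2}}{\zeta-z}\,d\zeta
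\]
gives $|g(z)|\leq CM$ on the lines $\Im z=\pm y$. Shift the integral defining $\widehat f$ to $\Im t=\pm\beta y$, and use Proposition~\ref{prop:U}(3). For $|p|\leq2\lambda\beta$, this yields
\[
|\widehat f(p)|e^{2\pi\beta|p|}\leq C\beta M\exp\Big(4\pi\beta^2\big(U(iy)+(1-y)\lambda\big)\Big).
\]
Hence $M_{\rm in}\leq\frac12e^{-\gamma\beta^2}M_{\rm out}$, for a suitable $\gamma>0$ and large $\beta$.

The functional $f\mapsto\int_{|p|\leq2\lambda\beta}\widehat fE_0$ is thus bounded by $M_{\rm out}/2$. The quantity $M_{\rm out}$ is a norm on a direct sum of two weighted $L^1$ spaces. By the Hahn--Banach theorem, the functional equals
\[
\int_{|t|\geq\kappa\beta}f\nu_1-\int_{|p|>2\lambda\beta}\widehat fE,
\]
where $|\nu_1|\leq\frac12e^{4\pi\beta|t|}$ and $|E|\leq\frac12e^{2\pi\beta|p|}$. Replace $E$ by its even part, and take $\nu(t)=\nu_1(t)+\nu_1(-t)$.
\end{proof}

\section{Poincar\'e series} \label{sec:poincare}

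In this section, we turn a seed whose transform has a gap into a modular invariant function. Write $\tau=u+iv$. For $j\in\Z$ and $t$ real or imaginary, let
\[
\phi_{j,t}(\tau)=\sqrt v\,e^{2\pi iju}e^{-2\pi v(t^2+|j|)} .
\]
The factor $\sqrt v\,|\eta|^2$ is modular invariant. Multiplication by it sends $\chi_h\overline{\chi_{\bar h}}$, for $h,\bar h>0$, to $\phi_{j,t}$ with $j=h-\bar h$ and $t^2=2\min(h,\bar h)-b^2$. The energy is $b^2+t^2+|j|$. The vacuum term is sent to
\begin{equation} \label{eqn:vacuum}
\phi_{0,ib}-\phi_{1,ib}-\phi_{-1,ib}+\phi_{0,ib_1},\qquad b_1=\sqrt{b^2-2}.
\end{equation}

Given $J\in\Z$ and $t\geq0$, define $x,y\geq0$ and $s$ by
\[
\min(x,y)=t,\qquad x^2-y^2=2J,\qquad s=x+y=t+\sqrt{t^2+2|J|}.
\]
We will use that $s\geq2t$, that $1\leq ds/dt\leq2$, and that $t^2+|J|\geq s^2/4$.

For an even function $D$ and a spin $j\leq0$, put $\omega=2\pi\sqrt{2|j|}$. For $x,y\geq0$, define
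\begin{equation} \label{eqn:KG}
\psi(x,y)=\frac{D(x+y)+D(x-y)}2-\frac{\omega y}2\int_{-y}^y\frac{J_1(\omega\sqrt{y^2-r^2})}{\sqrt{y^2-r^2}}D(x+r)\,dr .
\end{equation}
For $j>0$, exchange the roles of $x$ and $y$. Extend $\psi$ evenly in both variables. Formula~\eqref{eqn:KG} is the classical solution of $\psi_{yy}=\psi_{xx}-\omega^2\psi$ with initial value $D$ and initial velocity $0$. In particular, for $j\leq0$,
\begin{equation} \label{eqn:point}
D(p)=\cos(2\pi tp)\quad\Longrightarrow\quad\psi=\cos(2\pi tx)\cos\big(2\pi y\sqrt{t^2+2|j|}\big).
\end{equation}
Since $|J_1(z)|\leq z/2$ for $z\geq0$, we have in every case
\begin{equation} \label{eqn:speed}
|\psi(x,y)|\leq(1+4\pi^2|j|s^2)\sup_{|p|\leq s}|D(p)|,\qquad s=|x|+|y| .
\end{equation}

\begin{proposition} \label{prop:poincare}
Let $j\in\Z$, and let $\sigma$ be a seed whose transform $D$ vanishes on $(-X,X)$, where $X\geq1$. With $S(j,J;m)$ denoting the Kloosterman sum, put
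\[
\rho_J(t)=\frac4{\max(x,y)}\sum_{1\leq m\leq s/X}\frac{S(j,J;m)}m\,\psi\Big(\frac xm,\frac ym\Big).
\]
Then $\int\phi_{j,t}\,d\sigma(t)+\sum_{J\in\Z}\int_0^\infty\phi_{J,t}\,\rho_J(t)\,dt$ is invariant under $\SL(2,\Z)$.
\end{proposition}

Note that $\rho_J$ vanishes for $s<X$. The sums $S(j,J;m)$ are real, at most $m$ in absolute value, and equal to $1$ for $m=1$.

\begin{proof}
By \eqref{eqn:transform}, the function $\Phi=\int\phi_{j,t}\,d\sigma$ equals
\begin{equation} \label{eqn:Phi}
\Phi(\tau)=2^{-1/2}e^{2\pi iju-2\pi|j|v}\int_\R e^{-\pi p^2/2v}D(p)\,dp .
\end{equation}
The gap in $D$ makes this $O(v^2)$ as $v\to0$. The Poincar\'e series $\sum\Phi(\gamma\tau)$, over the cosets of the translations in ${\rm PSL}(2,\Z)$, therefore converges absolutely and is invariant. We compute its Fourier expansion.

First, we claim that
\begin{equation} \label{eqn:S}
\Phi(-1/\tau)=\sqrt v\iint_{\R^2}e^{\pi i\tau x^2-\pi i\bar\tau y^2}\psi(x,y)\,dx\,dy .
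\end{equation}
By \eqref{eqn:KG} and \eqref{eqn:Phi}, each side is the integral of $D$ against an even kernel that is integrable against every exponential. For $D=\cos(2\pi tp)$ the two sides agree, by \eqref{eqn:point} and the Fourier transform of a Gaussian. So the kernels agree, which proves the claim.

Apply \eqref{eqn:S} at $m^2\tau$, and change variables from $(x,y)$ to $(J,t)$, with $J$ now real. In each quadrant, $dx\,dy=dJ\,dt/\max(x,y)$. We obtain
\[
\Phi\Big(\frac{-1}{m^2\tau}\Big)=\int_\R e^{2\pi iJu}g_m(J)\,dJ,
\]
where
\[
g_m(J)=\frac{4\sqrt v}m\int_0^\infty e^{-2\pi v(t^2+|J|)}\frac{\psi(x/m,y/m)}{\max(x,y)}\,dt .
\]
The function $g_m$ is continuous. Indeed, $\psi$ vanishes near the origin, and the integral term in \eqref{eqn:KG} is continuous. In the other two terms, we can take $x\pm y$ as the variable of integration. The term with $x-y$ vanishes identically for $J$ near $0$. Since $\Phi(-1/m^2\tau)=O(u^{-4})$ for fixed $v$, Poisson summation in $u$ applies.

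A coset with bottom row $(m,\ell)$, where $m\geq1$, contributes
\[
e^{2\pi ij\bar\ell/m}\,\Phi\Big(\frac{-1}{m^2(\tau+\ell/m)}\Big),\qquad\ell\bar\ell\equiv1\bmod m .
\]
The sum over all $\ell$ coprime to $m$ is therefore $\sum_{J\in\Z}S(j,J;m)g_m(J)e^{2\pi iJu}$. Now sum over $m$. By \eqref{eqn:speed}, $\psi(x/m,y/m)=0$ for $m>s/X$, and all the sums converge absolutely.
\end{proof}

\section{Choice of seeds} \label{sec:seeds}

In this section, we combine seven seeds to obtain a positive continuous spectrum. As with the Eisenstein part in \cite{dCDV}, an explicit positive term will dominate everything else.

\begin{proposition} \label{prop:continuous}
Let $\kappa/2<\lambda<\kappa$, let $b$ be large, and put $X=2\lambda b$. There is a modular invariant function consisting of the vacuum \eqref{eqn:vacuum}, two further states of multiplicity $1$ with $h,\bar h>0$, integer spin, and energy at least $2b^2$, and a continuous part $\sum_J\int_0^\infty\phi_{J,t}\,\rho_J(t)\,dt$ such that
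\[
\rho_J(t)=0\quad\text{for }s<X,\qquad e^{3bs}\leq\rho_J(t)\leq e^{7bs}\quad\text{for }s\geq X .
\]
\end{proposition}

\begin{proof}
Fix $\lambda'$ between $\lambda$ and $\kappa$, and take $\gamma$ from Proposition~\ref{prop:extend} for $\lambda'$. For $0<\delta<1/4$, put
\[
\beta=(1-2\delta)b,\qquad b_2=(1-\delta)b,\qquad X'=2\lambda'\beta,\qquad j_0=\lceil2b^2\rceil .
\]
Choose $\delta$ small enough that, for large $b$,
\[
bX\leq\beta X',\qquad b^5e^{2\pi(b-\beta)X'}\leq e^{\gamma\beta^2}.
\]
Then $X<X'<2X$.

Start with six point masses. Four are the signed terms of \eqref{eqn:vacuum}. The other two are $\phi_{\pm j_0,ib_2}$, which are the two further states. Each has transform $D=\pm\cosh(2\pi b_*p)$ for some $b_*\leq b$. To each, add the seed $\nu\,dt$ of the same spin given by Proposition~\ref{prop:extend}, with $E_0=-D$ on $|p|<X$ and $E_0=0$ on $X\leq|p|\leq X'$. The seventh seed has spin $0$ and no atom. It is given by the same proposition, with
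\[
E_0=0\quad(|p|<X),\qquad E_0=b^5e^{2\pi b|p|}\quad(X\leq|p|\leq X').
\]
All seven transforms vanish on $(-X,X)$. Add up the invariant functions from Proposition~\ref{prop:poincare}. Write the total density, including the functions $\nu$, as $\rho_J(t)=4A/\max(x,y)$. The functions $\nu$ contribute only where $s\geq2\kappa\beta>X'$. In particular, $A=0$ for $s<X$.

\smallskip
\emph{The range $X\leq s\leq X'$.} Only $m=1$ contributes. The seventh seed has $\omega=0$ in \eqref{eqn:KG}, so it contributes at least $\frac12b^5e^{2\pi bs}$. By \eqref{eqn:speed}, the others contribute $O(b^4e^{2\pi bs})$. Thus $A\geq e^{2\pi bs}$.

\smallskip
\emph{The range $s>X'$.} Here $b\leq Cs$. By \eqref{eqn:point}, the six point masses contribute to the term $m=1$ the function
\[
\psi_0=V(x)V(y)+\cosh(2\pi b_2x)\cos(2\pi ky)+\cos(2\pi kx)\cosh(2\pi b_2y),
\]
where $V(x)=\cosh(2\pi bx)-\cosh(2\pi b_1x)$ and $k=\sqrt{2j_0-b_2^2}\leq2b$. The values of the seventh transform on $[-X',X']$ contribute a non-negative amount to this term. Everything else is $O(s^Ce^{2\pi\beta s})$, as we now check.
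\begin{itemize}
\item The remaining parts of the transforms $E$ are bounded on $|p|\leq s$ by $\max(e^{2\pi bX},e^{2\pi\beta s})=e^{2\pi\beta s}$, and \eqref{eqn:speed} applies.
\item There are at most $s$ terms with $m\geq2$. Each is $O(s^Ce^{\pi bs})$ by \eqref{eqn:speed}.
\item The functions $\nu$ are at most $e^{4\pi\beta t}\leq e^{2\pi\beta s}$.
\end{itemize}

To bound $\psi_0$ from below, assume by symmetry that $x\geq y$. If $y\leq1/(12b)$, then $\cos(2\pi ky)\geq1/2$ and $V(x)V(y)\geq0$. So
\[
\psi_0\geq\tfrac14e^{2\pi b_2x}-2\geq\tfrac1{10}e^{2\pi b_2s}.
\]
If $y\geq1/(12b)$, then $b-b_1\geq1/b$ gives
\[
V(y)\geq2\pi y(b-b_1)\sinh(2\pi b_1y)\geq C^{-1}b^{-2}e^{2\pi b_1y},
\]
and the same bound holds for $x$. Since $b_1-b_2\geq\delta b/2$ and $s\geq2\lambda b$, we get
\[
\psi_0\geq C^{-1}b^{-4}e^{2\pi b_1s}-2e^{2\pi b_2s}\geq e^{2\pi b_2s}.
\]
Finally, $b_2-\beta=\delta b$, so the errors are negligible in both cases.

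\smallskip
For all $s\geq X$ we therefore have $\frac1{20}e^{2\pi b_2s}\leq A\leq s^Ce^{2\pi bs}$, where the upper bound follows from \eqref{eqn:speed}. This implies the stated bounds on $\rho_J$.
\end{proof}

\section{Integer multiplicities} \label{sec:round}

In this section, we replace the continuous spectrum by unit point masses. The main step rounds a large density on an interval while leaving its low frequencies exactly unchanged. Its first half uses Brouwer's theorem, following the approach to equal-weight quadrature in \cite{BRV}.

\begin{proposition} \label{prop:round}
Let $R$ be larger than an absolute constant, and let $I\subset[0,R]$ be a closed interval of length at least $1/2$. Let $w$ be a measurable function on $I$ with integer integral and $R^{10}\leq w\leq e^{R^{5/2}}$. Then there are $\int w$ points $t_i\in I$, and a function $\nu$ on $[2R,\infty)$ with $\|\nu\|_1,\|\nu\|_\infty\leq e^{-R^2}$, such that the transform $D$ of
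\[
\sigma=\sum_i\delta_{t_i}-w\,dt+\nu\,dt
\]
vanishes for $|p|\leq R$ and satisfies $|D(p)|\leq2e^{-R^2}$ for $|p|\leq R^2/40$.
\end{proposition}

\begin{proof}
Let $N=\lceil R^3\rceil$. All polynomials below are real and have degree at most $N$. We first choose the points so that $\xi=\sum\delta_{t_i}-w\,dt$ annihilates every polynomial.

Let $\mathcal B$ be the compact convex set of polynomials $B$ with $\int_IB=0$ and $\sup_I|B|\leq R^{10}/2$. For $B\in\mathcal B$, let $t_i(B)$ be the point where the integral of $w+B$ from the left end of $I$ reaches $i$. These points depend continuously on $B$. Define a polynomial $T=T(B)$ by requiring
\[
\int_IgT=\int_Ig\,(w+B)-\sum_ig(t_i(B))
\]
for every polynomial $g$. Taking $g=1$ gives $\int_IT=0$. The right side is bounded by the total variation of $g$ on $I$, which is at most $2N\|g\|_\infty$. Take $g=T$, and use the inequality $\|T\|_\infty^2\leq(N+1)^2\|T\|_2^2/|I|$, which follows from expansion in Legendre polynomials. This gives $\|T\|_\infty\leq4(N+1)^3$, so $T$ maps $\mathcal B$ to itself. A fixed point provides the required points.Next we construct $\nu$. On the plane slit along $|x|\geq2R$, put
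\[
\varrho(z)=\sqrt{4R^2-z^2},\qquad G(z)=\frac{e^{-2\pi R\varrho(z)}}{(1+\varrho(z))^2}.
\]
Since $\Re\varrho(z)\geq|\Im z|$, we have $|\cos(2\pi pz)G(z)|\leq|1+\varrho(z)|^{-2}$ for $|p|\leq R$. Let $G_+$ denote the boundary values from above. Cauchy's formula gives
\[
\cos(2\pi pt)=\frac1\pi\int_{|x|\geq2R}\cos(2\pi px)\frac{\Im G_+(x)}{G(t)(x-t)}\,dx\qquad(t\in I,\ |p|\leq R).
\]
So $D$ vanishes on $[-R,R]$ if we take $\nu(x)=\nu_1(x)+\nu_1(-x)$, where
\[
\nu_1(x)=-\frac{\Im G_+(x)}\pi\int\frac{d\xi(t)}{G(t)(x-t)} .
\]
The last integrand is holomorphic in $t$, and at most $e^{17R^2}$, on the disc $|t|\leq3R/2$. Since $\xi$ annihilates its Taylor polynomial, the integral is at most $2(2/3)^Ne^{17R^2}\|\xi\|$. Now $\|\xi\|\leq2Re^{R^{5/2}}$ and $|G_+(x)|=(1+x^2-4R^2)^{-1}$, which gives the bounds on $\nu$.

For $|p|\leq R^2/40$, Taylor's theorem bounds the transform of $\xi$ by $\|\xi\|(2\pi R|p|)^N/N!\leq2^{-N}\|\xi\|\leq e^{-R^2}$.
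\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from Proposition~\ref{prop:continuous}, with densities $\rho=(\rho_J)$, and put $X_n=X+n$. We construct invariant functions $Z_n$ for $n\geq0$. Each consists of the vacuum, the two further states, finitely many unit masses in $s\geq X$, and densities $\rho^{(n)}$ with
\begin{equation} \label{eqn:induction}
\begin{aligned}
\rho^{(n)}&=0&&(s<X_n),\\
\rho/4\leq\rho^{(n)}&\leq2\rho&&(s\geq X_n),\\
|\rho^{(n)}-\rho|&\leq(1-2^{-n})e^{bs}&&(s\geq X_{n+1}).
\end{aligned}
\end{equation}
Take $\rho^{(0)}=\rho$. Given $Z_n$, put $R=X_{n+2}$, and note that $b\leq2R$. The shell $s<X_{n+1}$ meets only the spins with $\sqrt{2|J|}<X_{n+1}$, and there are at most $R^2$ of these. For each such $J$, let
\[
I=\{t\geq0:X_n\leq s\leq X_{n+2}\},\qquad w=\begin{cases}\rho^{(n)}_J&(s<X_{n+1}),\\ \theta\rho^{(n)}_J&(s\geq X_{n+1}).\end{cases}
\]
The interval $I$ has length between $1/2$ and $2$. The part with $s\geq X_{n+1}$ has $\rho^{(n)}_J$-mass at least $4$, so we can choose $\theta\in[1/4,1/2]$ making $\int_Iw$ an integer. Since $\frac1{16}e^{3b(R-2)}\leq w\leq2e^{7bR}$, Proposition~\ref{prop:round} applies and gives a seed $\sigma$. Its transform vanishes on $[-R,R]$. It also satisfies $|D(p)|\leq e^{b|p|/2}$ for all $p$, where for $|p|\geq R^2/40$ we use the trivial bound $\|\sigma\|\leq9e^{7bR}$.

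For each such $J$, add to $Z_n$ the invariant function given by Proposition~\ref{prop:poincare} for $\sigma$ with spin $J$. Call the result $Z_{n+1}$. This adds unit masses and subtracts the densities $w$, so it clears the shell $s<X_{n+1}$ and removes at most half of the density in the next shell. The remaining changes come from the functions $\nu$ and from the densities in Proposition~\ref{prop:poincare}. They are supported in $s\geq X_{n+2}$. By \eqref{eqn:speed}, their total is at most $s^7e^{bs/2}\leq2^{-n-1}e^{bs}$. Thus \eqref{eqn:induction} holds for $n+1$.

Step $n$ creates at most $4X_{n+2}^2e^{7bX_{n+2}}$ masses, all with $s\geq X_n$, and these are never altered. Since $|\phi_{J,t}|\leq\sqrt v\,e^{-\pi vs^2/2}$, the sum over all the masses converges absolutely, and the continuous part of $Z_n$ tends to $0$. The limit of $Z_n$ is therefore invariant and purely discrete. Each new state has $h,\bar h\geq b^2/2$ and energy at least
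\[
b^2+X^2/4=(1+\lambda^2)b^2 .
\]
Divide by $\sqrt v\,|\eta|^2$, and take $\lambda$ close to $\kappa$.
\end{proof}

Corollary~\ref{cor:main} follows from Theorems~\ref{thm:upper} and \ref{thm:main}, since $9.126<1/\alpha<9.127$.

\section{Fake lattices} \label{sec:lattice}

In this section, we prove Theorem~\ref{thm:lattice}. In place of Proposition~\ref{prop:extend}, we use the concentration inequality of \cite[Chapter 1]{O1}.

\begin{theorem}[OpenAI] \label{thm:openai}
For $0<\lambda<1/\pi$, there are $C,\gamma>0$ such that the following holds for large $d$. Every real radial Schwartz function $g$ on $\R^d$ with $\widehat g=-g$ and $g(0)=0$ satisfies
\[
\int_{|x|<\lambda\sqrt d}|g|\leq Ce^{-\gamma d}\|g\|_1 .
\]
\end{theorem}

We may assume $\lambda>(2\pi e)^{-1/2}$. Put $X_n=\lambda\sqrt d+n$, and let $A(r)=2\pi^{d/2}r^{d-1}/\Gamma(d/2)$ be the area of the sphere of radius $r$. By Stirling's formula, $A(X_0)$ is exponentially large in $d$.

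The hypothesis $g(0)=0$ can be removed. Indeed, $g_0=e^{-2\pi|x|^2}-2^{-d/2}e^{-\pi|x|^2/2}$ satisfies $\widehat g_0=-g_0$. As $d\to\infty$, we have $g_0(0)\to1$ and $\|g_0\|_1\leq2$, and the integral of $|g_0|$ over $|x|<X_0$ tends to $0$. Any $g$ with $\widehat g=-g$ has $|g(0)|\leq\|g\|_1$. Subtracting a multiple of $g_0$ from $g$ and applying Theorem~\ref{thm:openai} gives
\[
\int_{|x|<X_0}|g|\leq\frac12\int_{|x|\geq X_0}|g| .
\]
Also $g(0)+\int g=0$. By the Hahn--Banach theorem, there is a density $\rho$ on $[X_0,\infty)$, with $\frac12A\leq\rho\leq\frac32A$, such that
\[
g(0)+\int g(r)\rho(r)\,dr=0
\]
for all these $g$. In other words, the radial measure $\delta_0+\rho\,dr$ is its own Fourier transform.

We now round this measure as in Section~\ref{sec:round}. At step $n$ we have a self-dual measure consisting of $\delta_0$, finitely many spheres of mass $2$, and a density $\rho^{(n)}$. This density vanishes for $r<X_n$ and lies between $A/8$ and $2A$ for $r\geq X_n$. For $r\geq X_{n+1}$, it satisfies
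\[
|\rho^{(n)}-\rho|\leq A\sum_{k<n}3X_{k+2}^{-2}\leq A/4 .
\]
Let $R=X_{n+2}$. On $[X_n,R]$, let $w$ equal $\rho^{(n)}$ below $X_{n+1}$ and $\theta\rho^{(n)}$ above it, with $\theta\in[1/4,1/2]$ chosen to make $\int w$ an even integer. Proposition~\ref{prop:round} applies to $w/2$. Let $\sigma$ be twice the resulting measure, spread uniformly over spheres in $\R^d$.

The value $\widehat\sigma(p)$ is twice the average of $D(p\cdot e)$ over unit vectors $e$. It therefore vanishes for $|p|\leq R$, and is at most $4e^{-R^2}$ in absolute value for $|p|\leq R^2/40$. For larger $p$, we use that the transform of the probability measure on a sphere of radius $r$ is at most $\Gamma(d/2)(\pi r|p|)^{1-d/2}$, because $|J_{d/2-1}|\leq1$. Since $X_n\geq R/2$ and $2\int w\leq8A(R)$, this gives
\[
|\widehat\sigma(p)|\leq16\pi\cdot80^{d/2-1}R^{2-d/2}+2e^{-R^2}\leq2R^{-2}
\]
when $d$ is large.

Add the self-dual measure $\sigma+\widehat\sigma$. This adds spheres of mass $2$ and subtracts $w$. Otherwise it changes the density only for $r\geq R$, and there by at most $3R^{-2}A$. So the induction continues. The total mass within radius $r$ is bounded by a polynomial in $r$, uniformly in $n$. Hence the measures converge as tempered distributions, and the limit is the formula in Theorem~\ref{thm:lattice}. \qed

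\end{document}
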